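# Two glass transitions in the many-state Potts glass: Exact equilibrium at all temperatures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the Parisi order parameter of the color-balanced mean-field Potts glass at every temperature when the number $p$ of states is large. We prove that there are exactly two transitions. At the first, the paramagnet freezes discontinuously into a state with one level of replica-symmetry breaking. At the second, the upper overlap opens into a single interval with a smooth positive density, and this structure persists at all lower temperatures. We obtain sharp asymptotics for both transition temperatures. The proof compares the $p$-component cavity field with the field of an Ising spin glass, with errors that stay small on every overlap scale.

## I. Introduction

A mean-field glass can lose ergodicity in two ways. Its states may form a finite hierarchy, in the simplest case one-level replica-symmetry breaking (1RSB), or their overlaps may fill a continuum. The Potts glass is expected to do both. Gross, Kanter and Sompolinsky [1] predicted two distinct glass phases, with discontinuous freezing for $p>4$. The lower transition is of the kind found by Gardner in the multi-spin Ising glass [2]. Janiš, Kauch and Klíč [3] solved the Potts glass asymptotically near the critical point for $p<4$. Their expansion cannot reach a discontinuous transition. From the negative entropy of 1RSB solutions they inferred that the ultimate equilibrium state should break replica symmetry continuously.

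The free energy of the Potts glass is now known rigorously [4,5], and its symmetric order parameter is unique [6]. For large $p$ one must impose equal color frequencies, since otherwise the color symmetry breaks [7]. The high-temperature phase is treated in [8]. The shape of the order parameter, however, has been determined for Ising rather than Potts spins. Lopatto [9] proved that the Sherrington–Kirkpatrick (SK) model has interval support at all subcritical temperatures, and Zhou [10] established both transitions of the multi-spin Ising glass. Pei [11] gave a quantitative curvature inequality for the SK model. These works rely on the cavity field being one-dimensional. We know of no corresponding phase diagram for any Potts glass with $p\ge3$.

In this paper we prove the two-phase picture of [1] for all sufficiently large $p$ and all temperatures, and we locate the second transition. The main new step is a change of measure showing that overlaps near one are governed by competition between two colors only. It carries three Ising inequalities, quoted from the preprints [9,11] in Sec. IV A, over to the Potts glass. The way a curvature inequality excludes gaps in the support is also taken from [9,11].

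## II. Mean-field Potts glass

### A. Free energy

We take spins $\sigma_i\in\{1,\dots,p\}$, with each color occurring $N/p$ times, and Gibbs weight $e^{\beta H_N}$, where

$$H_N=\sqrt{p/2N}\sum_{i,j=1}^N g_{ij}\,\delta_{\sigma_i\sigma_j}\tag{1}$$

and the $g_{ij}$ are independent standard Gaussians. The temperature in the units of [3] is $T=\sqrt p/\beta$. We put $L=\ln p$ and $\theta=1-1/p$.

For a probability measure $\mu$ on $[0,1]$ let $\gamma(t)=\beta\mu([0,t])$. Let $\Phi(t,x)$, $x\in\mathbb R^p$, solve

$$\partial_t\Phi+\tfrac12\Delta\Phi=\tfrac12\gamma\,(1-|\nabla\Phi|^2),\qquad \Phi(1,x)=f(x)=\beta^{-1}\ln\sum_a e^{\beta x_a}.\tag{2}$$

The Parisi formula of Bates and Sohn [5] states that $(\beta N)^{-1}\mathbb E\ln Z_N$ converges to the minimum of

$$\mathcal P(\mu)=\Phi(0,0)+\frac\theta2\int_0^1\gamma(t)(1-t)\,dt .\tag{3}$$

Here $t$ labels the overlap matrix $tI/p+(1-t)\mathbf 1\mathbf 1^{\mathsf T}/p^2$, and we have subtracted $\frac\theta2\int_t^1\gamma$ from the usual Parisi solution. The functional is convex and has a unique minimizer $\mu_\beta$ [6].

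We use the standard regularity of Eq. (2) [6,12]. The solution is convex in $x$, and its spatial derivatives are bounded and depend continuously on $(t,\mu)$. Relations proved for step functions $\gamma$ therefore extend to all $\mu$.

### B. Stationarity and stability

We write

$$M=\nabla\Phi,\quad H=\nabla^2\Phi,\quad K=\operatorname{diag}M-MM^{\mathsf T},\quad n=1-|M|^2,\quad S_k=\|\nabla^k\Phi\|^2,$$

with Hilbert–Schmidt norms. The vector $M$ is a probability vector. The cavity field solves $dX=\gamma M\,dt+dW$ with $X_0=0$, where $W$ is a Brownian motion in $\mathbb R^p$. Expectations of functions of $(t,x)$ are taken at $x=X_t$.

With $\mathcal L=\partial_t+\frac12\Delta+\gamma M\cdot\nabla$, differentiation of Eq. (2) gives

$$\mathcal LM=0,\qquad \mathcal Ln=-S_2,\qquad \mathcal LS_2=S_3-2\gamma\operatorname{tr}H^3,\tag{4}$$

$$\mathcal LS_3-2\gamma\,\mathcal L\operatorname{tr}H^3=Q:=S_4-12\gamma\sum_{a,b,i,j}H_{ab}\Phi_{aij}\Phi_{bij}+6\gamma^2\operatorname{tr}H^4.\tag{5}$$

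We define

$$D(t)=\mathbb En,\qquad F(t)=\int_0^t[D(r)-\theta(1-r)]\,dr,\qquad \Lambda=F''=\theta-\mathbb ES_2 .\tag{6}$$

The function $D$ is nonincreasing, and $\Lambda''=-\mathbb EQ$ on intervals without mass.

Linearizing Eq. (2) gives $\delta\mathcal P=\frac\beta2\int F\,d(\delta\mu)$. Hence, as for Ising spins [13], $\mu$ is optimal exactly when it is carried by the minimum points of $F$. Since $F'(1)=D(1)>0$, the point $1$ is not one of them. At positive support points,

$$D(t)=\theta(1-t),\qquad \Lambda(t)\ge0 .\tag{7}$$

### C. Phase diagram

Throughout, $p$ is large. The constants $c,C>0$, and those implied by $O$ and $\asymp$, do not depend on $p,\beta,t,\mu$.

**Theorem.** *There is $p_0$ such that for every $p\ge p_0$ there exist $0<\beta_c<\beta_G<\infty$ with the following properties.*

1. *For $\beta\le\beta_c$, $\mu_\beta=\delta_0$.*
2. *For $\beta_c<\beta\le\beta_G$, $\mu_\beta$ consists of two atoms, at $0$ and at some $q\in(1-p^{-1/6},1)$.*
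3. *For $\beta>\beta_G$, the support is $\{0\}\cup[q_1,q_2]$ with $1-p^{-1/6}<q_1<q_2<1$. On $(q_1,q_2)$ the measure has a smooth density $\asymp\beta^{-1}(1-t)^{-3/2}$. Moreover*
$$1-q_1\asymp\beta_G^{-2},\quad 1-q_2\asymp\beta^{-2},\quad \mu_\beta(\{q_1\})\asymp\beta_G/\beta,\quad \mu_\beta(\{q_2\})\ge\tfrac13-o(1).$$

*As $p\to\infty$, we have $\beta\mu_\beta(\{0\})\sim2\sqrt L$ uniformly in $\beta>\beta_c$, and*

$$\beta_c\sim2\sqrt{\ln p},\qquad \beta_G\sim\frac{3\sqrt{2\pi}}{\Gamma(2-\sqrt2)}\,(4\pi\ln p)^{(\sqrt2-1)/2}\,p^{\,3-2\sqrt2}.\tag{8}$$

## III. Bounds on the local free energy

### A. Removing distant colors

For a nonempty set $A$ of colors let $\Phi^A$ solve Eq. (2) with the sum in $f$ restricted to $A$, and let $M^A=\nabla\Phi^A$. The natural scale of the field is

$$\ell=\ell(t)=\sqrt{1-t}+1/\beta .$$

**Lemma 1.** *The following hold at every $t$, with $\gamma=\gamma(t)$. Parts (a) and (b) also hold for each $\Phi^A$.*

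*(a) $\Phi\ge f$, $\;M_a\le e^{\gamma(x_a-\Phi)}$, $\;e^{\gamma\Phi}\le\sum_ae^{\gamma x_a}$, and $\gamma K\preceq H\preceq\beta K$.*

*(b) $S_k\le C_k\beta^{2k-2}n$ for $k\ge2$.*

*(c) $M_b\le M_b^{\{a,b\}}\le e^2e^{-(x_a-x_b)/\ell}$. If $a\in A$ and $x_a-x_b\ge r$ for all $b\notin A$, then*

$$0\le\Phi-\Phi^A\le p\min\{e\ell e^{-r/\ell},\gamma^{-1}e^{-\gamma r}\},\qquad |M-M^A|\le Cpe^{-r/\ell}.$$

*In particular $\gamma(\Phi-\Phi^A)\le Cpe^{-r/\ell}$ for $r>0$.*

*Proof.* By comparison, $\Phi$ lies between the solutions for $\gamma\equiv\beta$ and $\gamma\equiv0$. These are $f$ and $\mathbb Ef(x+W_{1-t})$.

On a step $[t,t')$ of height $m$,

$$e^{m\Phi(t,x)}=e^{-m^2(t'-t)/2}\,\mathbb Ee^{m\Phi(t',x+W_{t'-t})}.$$

Denote the corresponding tilted average by $\langle\cdot\rangle$ and values at $t'$ by primes. Then

$$M=\langle M'\rangle,\qquad H=\langle H'\rangle+m\operatorname{Cov}M',\qquad K=\langle K'\rangle+\operatorname{Cov}M'.$$

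Since $\gamma$ is nondecreasing and $x_a\le\Phi$, backward induction gives the bounds on $H$ and $M_a$. Summing the latter over $a$ completes (a).

The Ruelle cascade representation [14] gives $\Phi^A(t,x)=\mathbb Ef^A(x+\xi)$, with one centered random vector $\xi$ for all $A$ and $x$. Explicitly, $\xi_a=\beta^{-1}\ln\sum_\alpha v_\alpha e^{\beta z_a(\alpha)}-\frac12\int_t^1\gamma$, with cascade weights $v_\alpha$ and Gaussian fields $z(\alpha)$. The tensor $\beta^{1-k}\nabla^kf$ is the $k$th cumulant of a random basis vector with law $\nabla f$, so its norm is at most $C_k(1-|\nabla f|^2)$. Jensen's inequality gives (b).

The same representation transfers to $\Phi$ the elementary inequalities

$$0\le f-f^A\le\sum_{b\notin A}(f^{\{a,b\}}-x_a),\qquad |\nabla f-\nabla f^A|\le2\sum_{b\notin A}\partial_bf,\qquad \partial_bf\le\partial_bf^{\{a,b\}}.$$

It remains to bound $\varphi=\Phi^{\{a,b\}}-x_a$, a convex decreasing function of $r=x_a-x_b$. Part (a) gives $\varphi\le\gamma^{-1}e^{-\gamma r}$. Comparison with $\gamma\equiv0$ and the bound $\beta^{-1}\ln(1+e^{\beta s})\le\ell e^{s/\ell}$ give $\varphi\le e\ell e^{-r/\ell}$. Finally $M_b^{\{a,b\}}=-\varphi'(r)\le\varphi(r-\ell)/\ell$. ∎

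### B. Smoothness independent of the number of colors

**Lemma 2.** *If $\gamma\le1/\lambda$ on $[t,t+\lambda^2)\subset[0,1]$, then $S_k\le C_k\lambda^{2-2k}n$ at time $t$ for $k\ge2$, and*

$$\lambda^2\,\mathbb ES_2\le C[D(t)-D(t+\lambda^2)].$$

*The same holds for $\Phi^A$.*

*Proof.* We use Bernstein's method. Let $\tau$ be the time remaining until $t+\lambda^2$, put $\tilde S_k=\tau^{k-1}S_k$, and let $s^2=\sup\tilde S_2<\infty$. By Eq. (4), $\mathcal L[\tilde S_2-(1+2s)n]\ge0$. Itô's formula gives

$$\tilde S_2\le(1+2s)\,\big(n-\mathbb E[\,n\text{ at time }t+\lambda^2\mid X\text{ at the current time}\,]\big).$$

Thus $s^2\le1+2s$, which settles $k=2$.

The tensor $\mathcal L\nabla^k\Phi$ is $-\gamma$ times a sum of contractions of $\nabla^j\Phi$ with $\nabla^{k+2-j}\Phi$, $2\le j\le k$. If $\tilde S_2,\dots,\tilde S_{k-1}$ are bounded, it follows that

$$\tau\mathcal L\tilde S_k\ge\tilde S_{k+1}-C\sum_{j=2}^k\tilde S_j .$$

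Also $\tau\mathcal L(-n)=\tilde S_2$. For suitable constants $1\ll A_{k-1}\ll\dots\ll A_1$, the function $\tilde S_k+\sum_{j=2}^{k-1}A_j\tilde S_j-A_1n$ is therefore a subsolution. This gives $\tilde S_k\le A_1n$. ∎

### C. The first plateau

Fix $\delta=10^{-6}$ and $t_0=1-p^{-1/6}$. We call $\mu$ *admissible* if it is carried by $\{0\}\cup[t_0,1]$ and $y=\gamma(0)$ satisfies $|y/\sqrt L-2|\le\delta$. Put $\mathcal Z=e^{y\Phi(0,0)}$.

**Lemma 3.** *For admissible $\mu$ we have $\mathcal Z=p(1-O(p^{-c}))$, $D(t_0)\le2p^{-0.17}$ and $F'(t_0)<0$. If $F\ge0$ on $[t_0,1]$, then $F>0$ on $(0,t_0]$.*

*Proof.* For $t\le t_0$ the law of $X_t$ has density $\mathcal Z^{-1}e^{y\Phi(t,x)-y^2t/2}$ relative to that of $W_t$. Lemma 1(a) gives

$$p\ge\mathcal Z\ge p\,\mathbb P\big(W^1_{t_0}+yt_0\ge\max_{b>1}W^b_{t_0}\big)=p(1-O(p^{-c})).\tag{9}$$

This holds whenever $y\ge1.5\sqrt L$.

Next use $M_ae^{y\Phi}\le e^{yx_a}$ and $1-M_a\le\sum_{b\ne a}e^{y(x_b-x_a)}$. As in Gallager's bound [15], for $0<\kappa\le1$,

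$$D(t)\le\frac p{\mathcal Z}\,\mathbb E\Big(\sum_{b>1}e^{y(W^b_t-W^1_t-yt)/(1+\kappa)}\Big)^\kappa\le2p^\kappa\exp\Big(-\frac{\kappa y^2t}{2(1+\kappa)}\Big).$$

The choice $\kappa=y\sqrt{t/2L}-1$ gives

$$D(t)\le2p^{-\kappa^2},\qquad \tfrac12+\delta\le t\le t_0.\tag{10}$$

Here $\kappa\ge c$, and $\kappa^2\ge0.17>1/6$ for $t\ge1-\delta$. Hence $F'<0$ on $[\frac12+\delta,t_0]$.

Now assume $F\ge0$ on $[t_0,1]$. Then $F>0$ on $[\frac12+\delta,t_0]$. Write $F/\theta=t^2/2-\int_0^tg$, where $g=1-D/\theta\ge0$. The condition $F(1)\ge0$ and Eq. (10) give $\int_0^{1/2+\delta}g\le\delta+o(1)$. So $F>0$ on $[2\sqrt\delta,\frac12+\delta]$.

For small $t$, convexity gives $\Phi(t,x)\ge\Phi(t,0)+p^{-1}\sum_ax_a$. Also

$$\Phi(0,0)\le\mathbb E\Phi(t,W_t)\le\Phi(t,0)+\sqrt{2tL}.$$

With $M_a\le e^{y(x_a-\Phi)}$ we obtain

$$\mathbb E|M|^2\le p\mathcal Z^{-2}e^{y\sqrt{2tL}+2y^2t}\le p^{-1/2}\qquad(t\le1/100).$$

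Lemma 2 with $\lambda=1/y$ gives $\mathbb ES_2\le CLp^{-1/2}$ for $t\le1/200$. There $F''>0$, and $F(0)=F'(0)=0$. Since $2\sqrt\delta<1/200$, the proof is complete. ∎

## IV. Reduction to two colors

### A. The Ising field

A hat denotes quantities built from $\Phi^{\{1,2\}}$, and $\hat{\mathbb P}$ is the law of the corresponding diffusion in $\mathbb R^p$. With $Y=(x_1-x_2)/\sqrt2$ and $Z=(x_1+x_2)/2$,

$$\hat\Phi=Z+u(t,Y)/\sqrt2 .$$

Up to a rescaling and an additive function of $t$, $u$ is the zero-field SK Parisi solution for the same $\mu$ at inverse temperature $\hat\beta=\beta/\sqrt2$. Put $\hat\gamma=\gamma/\sqrt2$, $B=u_Y$ and $\chi=u_{YY}$. Then

$$\hat n=\frac{1-B^2}2,\quad \hat S_2=\frac{\chi^2}2,\quad \hat S_3=\frac{\chi_Y^2}2,\quad \operatorname{tr}\hat H^3=\frac{\chi^3}{2^{3/2}},\quad 2\hat Q=\chi_{YY}^2-12\hat\gamma\chi\chi_Y^2+6\hat\gamma^2\chi^4.\tag{11}$$

Under $\hat{\mathbb P}$ the processes $Y,Z,X^3,\dots,X^p$ are independent:

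- $Y$ is the Ising cavity field, whose density at time $t$ we call $\rho$.
- $Z_t$ is Gaussian with mean $\frac12\int_0^t\gamma$ and variance $t/2$.
- The other coordinates are Brownian motions.

We quote three results. They hold for every $\mu$ at every $t\in(0,1)$ with $\gamma(t)>0$.

- **(I1)** $\chi+\hat\gamma B^2$ is an even concave function of $B\in(-1,1)$ [9, inequality (S1)].
- **(I2)** $\rho e^{-\hat\gamma u}$ is an even log-concave function of $Y$ [9, inequality (S4)].
- **(I3)** If $t$ lies in an open interval without mass, then $2\hat{\mathbb E}\hat Q\ge10^{-3}\hat\gamma^2\hat{\mathbb E}\chi^4$ [11, Theorem 6(a)].

The proof of (I3) in [11] uses a finite-step inequality from a further preprint cited there.

Inequality (I3) extends to every such $t$. To see this, move the mass in $(t-\eta,t]$ to $t-\eta$ and the mass in $(t,t+\eta)$ to $t+\eta$, and let $\eta\to0$. Inequalities (I1) and (I2) extend to $t=1$, where $\chi=\hat\beta(1-B^2)$.

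**Lemma 4.** *Let $t\ge1/2$, $\ell\le1$ and $\gamma(t)>0$. Then $\rho\sqrt{1-B^2}$ is nonincreasing in $|Y|$, and*

$$\hat{\mathbb E}\hat n^2\ge c\hat D,\qquad \hat{\mathbb E}\chi^j\ge c\ell^{-j}\hat D\ \ (j=2,3),\qquad \hat{\mathbb E}\chi_Y^2\ge c\ell^{-4}\hat D .$$

*For $t<1$ we also have $\hat{\mathbb E}\hat Q\ge c(\hat{\mathbb E}|\hat Q|+\ell^{-6}\hat D)$.*

*Proof.* Take $Y\ge0$ and put $\chi_0=\chi(t,0)$. By (I1) and Lemma 1(a),

$$\chi_0(1-B)\le\chi\le\chi_0,\qquad -\chi_Y\ge2\hat\gamma B\chi,\qquad \chi\ge\hat\gamma(1-B^2).$$

Thus $1-e^{-\chi_0Y}\le B\le\chi_0Y$ and $\hat\gamma\le\chi_0$. Lemma 1(c) gives $B(C\ell)\ge1/2$, so $\chi_0\ge c/\ell$.

By (I2), $(\ln\rho)_Y\le\hat\gamma B$. This proves the monotonicity statement, and with it $\hat D\le C\rho(0)/\chi_0$.

Girsanov's formula writes $\rho$ as a constant times $e^{\hat\gamma u-Y^2/2t}$, times the average of $\exp(-\int_{[0,t]}u\,d\hat\gamma)$ over Brownian bridges ending at $Y$. Since $|B|\le1$, this gives $(\ln\rho)_Y\ge-\hat\gamma-Y/t$. Hence $\rho\ge c\rho(0)$ on $[0,2/\chi_0]$.

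On $[0,1/(2\chi_0)]$ we have $B\le1/2$ and $\chi\ge\chi_0/2$, which gives the bounds on $\hat n^2$ and $\chi^j$. Further, $\chi_Y(0)=0$, and $\chi(2/\chi_0)\le\chi_0/2$ because $\int_0^\infty\chi\,dY=1$. By Cauchy–Schwarz, the integrals of $\chi_Y^2$ and $\chi_{YY}^2$ over $[0,2/\chi_0]$ are at least $c\chi_0^3$ and $c\chi_0^5$. Therefore $\hat{\mathbb E}\chi_Y^2\ge c\ell^{-4}\hat D$ and

$$I_1:=\hat{\mathbb E}\chi_{YY}^2\ge c\ell^{-6}\hat D.$$

Put $I_2=\hat\gamma^2\hat{\mathbb E}\chi^4$. Integration by parts and the inequalities above give

$$\hat{\mathbb E}\chi\chi_Y^2=-\tfrac12\hat{\mathbb E}\,\chi^2[\chi_{YY}+\chi_Y(\ln\rho)_Y]\le\tfrac12(I_1\hat{\mathbb E}\chi^4)^{1/2}+\tfrac14\hat{\mathbb E}\chi\chi_Y^2 .$$

So $12\hat\gamma\hat{\mathbb E}\chi\chi_Y^2\le8\sqrt{I_1I_2}$, and $2\hat{\mathbb E}\hat Q\ge I_1/2-26I_2$. Together with (I3) this gives $\hat{\mathbb E}\hat Q\ge c(I_1+I_2)$. Since $\hat{\mathbb E}|\hat Q|\le C(I_1+I_2)$, the last assertion follows. ∎

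### B. Change of measure

In the rest of this section $\mu$ is admissible, $\beta\ge p^{1/13}$ and $t\ge t_0$. Then $\ell\le2p^{-1/13}$. We write $O(\ell^\infty)$ for a quantity that is $O(\ell^k)$ for every $k$. Such a term absorbs any power of $p$.

Let $\Psi=\Phi-\hat\Phi\ge0$. Under $\hat{\mathbb P}$, Eq. (2) gives $d\Psi=\nabla\Psi\cdot dW-\frac12\gamma|\nabla\Psi|^2dt$. Girsanov's density up to time $t$ is therefore $\exp\int_0^t\gamma\,d\Psi$, that is,

$$\frac{d\mathbb P}{d\hat{\mathbb P}}=e^{-y\Psi(0,0)}\exp\Big(\gamma(t)\Psi(t,X_t)-\int_{[t_0,t]}\Psi(r,X_r)\,d\gamma(r)\Big).\tag{12}$$

The history enters with a negative sign. It can therefore be dropped in upper bounds, which makes the following estimate uniform down to zero temperature.

Put

$$V=\max_{b\ge3}x_b,\qquad U=Z-V,\qquad R=\sqrt\ell,\qquad R_0=p^{-1/40},$$

$$w=\binom p2e^{-y\Psi(0,0)}\,\hat{\mathbb P}(U_t\ge0).$$

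**Lemma 5.** *Suppose $\int_{t_0}^t\gamma\le R_0$. Let $h(x)$ be symmetric in the colors, with $|h|\le Cn$. Let $\hat h(Y)$ satisfy $|\hat h|\le C\hat n$, and suppose $h-\hat h=O(\ell^\infty)$ on $\{U\ge R\}$. Then $p^{-C}\le w\le p^2$ and*

$$\mathbb Eh=w\,\hat{\mathbb E}\hat h+O\big(p^{-c}w\,\hat{\mathbb E}|\hat h|+\ell^{1/3}w\hat D\big)+O(\ell^\infty).\tag{13}$$

*Proof.* Let $G(r)=\hat{\mathbb P}(U_t\ge r)$. For $|r|\le1$ we have $G(r)\ge p^{-C}$, as one sees by requiring $V\le2\sqrt L$ and $Z\ge2\sqrt L+1$. Also $1\le e^{y\Psi(0,0)}\le p$. This proves the bounds on $w$.

Differentiating the Gaussian density of $Z$ gives

$$|G'|\le CG\sqrt{\ln(e/G)}\le C\sqrt L\,G\qquad(|r|\le1).\tag{14}$$

Let $\mathcal G_{12}=\{U\ge R,\ |x_1-x_2|\le R\}$, and define $\mathcal G_{ab}$ by permuting colors. These sets are disjoint for different pairs. Let $\mathcal T$ be the set where the three largest coordinates lie within $2R$ of each other. Outside $\mathcal T$ and all the $\mathcal G_{ab}$, the largest coordinate leads by more than $R$. There $n=O(\ell^\infty)$ by Lemma 1(c).

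*Two competing colors.* On $\{U_t\ge R\}$, Lemma 1(c) gives $\gamma(t)\Psi=O(\ell^\infty)$. The last exponential in Eq. (12) is then at most $1+O(\ell^\infty)$.

Consider the smaller event $\mathcal H=\{\min_{[t_0,t]}U\ge R_0\}$, and put $\ell_0=\ell(t_0)$. On $\mathcal H$ the integral in Eq. (12) is at most

$$p\int_0^\infty\min\{e\ell_0e^{-R_0/\ell_0},\,s^{-1}e^{-sR_0}\}\,ds\le Cpe^{-R_0/\ell_0}.$$

So on $\mathcal H$ the exponential equals $1+O(p^{-c})$.

During $[t_0,t]$ the drift of $Z$ contributes at most $R_0/2$. All Brownian increments are below $R_0/2$, except with probability $O(e^{-p^c})$. Thus $\hat{\mathbb P}(\mathcal H)\ge G(3R_0)-O(e^{-p^c})$. By Eq. (14), both $\mathcal H$ and $\{U_t\ge R\}$ have probability $G(0)(1+O(p^{-c}))$.

Both events are independent of $Y$, and $\hat h=O(\ell^\infty)$ when $|x_1-x_2|>R$. Summing over pairs, the sets $\mathcal G_{ab}$ contribute

$$w\hat{\mathbb E}\hat h+O(p^{-c}w\hat{\mathbb E}|\hat h|)+O(\ell^\infty).$$

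*Three or more competing colors.* If $a$ is the leading color, then $n\le2\sum_{b\ne a}M_b^{\{a,b\}}$. If $x_1\ge x_2$, then $\hat M_2\le\hat n$. By symmetry and Lemma 1(c),

$$\mathbb E[n;\mathcal T]\le2p^2\,\mathbb E[\hat n;\ \mathcal T,\ x_1=\max_ax_a,\ x_1-x_2\le R]+O(\ell^\infty).$$

On the last event $|U|\le2R$. Apply Lemma 1(a,c) with $A$ the set of colors within $R$ of $x_1$. This gives

$$e^{\gamma\Psi}\le2|A|\le2(2+\mathcal N),\qquad \mathcal N=\#\{b\ge3:x_b\ge V-R\}.$$

Choose a level exceeded on average by $p^{1/200}$ of the coordinates $X^3_t,\dots,X^p_t$ under $\hat{\mathbb P}$. Except with probability $O(e^{-p^c})$, $V$ exceeds this level and at most $p^{1/100}$ coordinates exceed the level minus $R$. In that case $\mathcal N\le p^{1/100}$.

Since $Z$ has bounded density and is independent of $(V,\mathcal N)$, Eq. (14) gives

$$\hat{\mathbb E}[2+\mathcal N;|U|\le2R]\le Cp^{1/100}\sqrt L\,R\,G(0)\le C\ell^{1/3}G(0).$$

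Now drop the integral in Eq. (12) and use the independence of $Y$. We obtain $\mathbb E[n;\mathcal T]\le C\ell^{1/3}w\hat D+O(\ell^\infty)$. ∎

### C. Concavity of the stability function

We call $\mu$ *regular* if in addition $\gamma\le C/\ell$ on $[t_0,1]$. Then $\int_{t_0}^1\gamma\le Cp^{-1/12}<R_0$, so Lemma 5 applies at every $t\ge t_0$.

Let $g,g_1,g_2,\dots$ be independent standard Gaussians, and define

$$\varepsilon=\frac1{2\sqrt{2\pi}}\,\mathbb P\Big(\sqrt L+\frac g{\sqrt2}\ge\max_{b\le p-2}g_b\Big).\tag{15}$$

**Lemma 6.** *Let $\mu$ be regular. For $h=n,\ S_2,\ \operatorname{tr}H^3,\ S_3,\ Q$, with $j=0,2,3,4,6$ respectively and $t<1$ in the last case,*

$$\mathbb Eh=(1+O(p^{-c}))\,w\hat{\mathbb E}\hat h\asymp\ell^{-j}w\hat D .\tag{16}$$

*In particular, $\Lambda$ is strictly concave on every subinterval of $(t_0,1)$ without mass.*

*If also $\gamma=y$ on $[0,t)$ and $y=2\sqrt L+O(p^{-c})$, then*

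$$D=(1+O(p^{-c}))\frac\varepsilon2\int(1-B^2)\,dY,\qquad \mathbb ES_2=(1+O(p^{-c}))\frac\varepsilon2\int\chi^2\,dY.\tag{17}$$

*Proof.* We have $S_k\le C_k\ell^{2-2k}n$, and likewise for $\hat\Phi$. This follows from Lemma 2 with $\lambda=c\sqrt{1-t}$ if $1-t\ge\beta^{-2}$, and from Lemma 1(b) otherwise. Hence $\ell^j|h|\le Cn$ and $\ell^j|\hat h|\le C\hat n$.

Within distance $R/4$ of $\{U\ge R\}$ we have $\Psi=O(\ell^\infty)$, while $\|\nabla^5\Psi\|\le C\ell^{-4}$. By interpolation, the first four derivatives of $\Psi$ are $O(\ell^\infty)$ on $\{U\ge R\}$. So Lemma 5 applies to $\ell^jh$.

The additive error $O(\ell^\infty)$ is harmless because $\hat D\ge\ell^C$. Indeed, $\chi_0\le C/\ell$ gives $\hat D\ge c\,\hat{\mathbb P}(|Y_t|\le c\ell)$. Girsanov's formula and Cauchy–Schwarz bound this probability below by $c\ell^2\exp(-\int_0^t\hat\gamma^2)$. Regularity gives $\int_0^t\hat\gamma^2\le C\ln(1/\ell)$. Equation (16) now follows from Lemma 4.

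In the last case of the lemma,

$$\rho(Y)=(2\pi t)^{-1/2}\exp\big(-y\hat\Phi(0,0)+yu/\sqrt2-y^2t/4-Y^2/2t\big).$$

For $|Y|\le R$ we have $u=O(R)$. Equations (9) and (14) then give $w\rho(Y)=\varepsilon(1+O(p^{-c}))$. The region $|Y|>R$ contributes $O(\ell^\infty)$, which proves Eq. (17). ∎

## V. Equilibrium states of the Potts glass

### A. Freezing and the one-level state

Let $\beta\ge(2-\delta/2)\sqrt L$. We first minimize $\mathcal P$ over measures carried by $\{0\}\cup[t_0,1]$.

The trial function $\gamma\equiv y_*:=\min(\beta,2\sqrt L)$ on $[0,1)$ gives $\mathcal P\le L/y_*+\theta y_*/4$. On the other hand, $\mathcal P\ge\Phi(0,0)+\theta y/4$.

If $y\le1.5\sqrt L$, Jensen's inequality gives $\Phi(0,0)\ge\mathbb E\max_aW^a_{t_0}-y/2$. Then $\mathcal P\ge1.03\sqrt L$, which exceeds the trial value. So Eq. (9) applies, and

$$\frac{L-O(p^{-c})}y+\frac{\theta y}4\le\frac L{y_*}+\frac{\theta y_*}4 .$$

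Since $y\le\beta$, this forces

$$y=\min(\beta,2\sqrt L)+O(p^{-c}).\tag{18}$$

The restricted minimizer is therefore admissible and has an atom at zero. Its first-order condition gives $F\ge F(0)=0$ on $[t_0,1]$. By Lemma 3 it satisfies the unrestricted condition, so it equals $\mu_\beta$, and $t_0$ is not in its support.

Next consider $\mu=\delta_0$. Here $D(t)$ is a fixed nonincreasing function of $\beta^2t$. Hence the condition $F\ge0$ holds on an interval $\beta\le\beta_c$. Equation (18) gives $\beta_c\le2\sqrt L+1$.

For the lower bound take $\beta=(2-\eta)\sqrt L$ with fixed $0<\eta\le\delta/2$. Itô's formula for $\operatorname{Ent}=-\sum_aM_a\ln M_a$ gives the identity [16]

$$\frac{\beta^2}2\int_0^1D\,dt=L-\mathbb E\operatorname{Ent}(M_1).$$

Since $\operatorname{Ent}\le\ln2+nL$ and $D(1)=o(1)$, we find $F(1)=2(2-\eta)^{-2}-\frac12+o(1)>0$. As $|F'|\le1$, $F$ is positive on $[t_0,1]$. Lemma 3 shows that $\delta_0$ is optimal. Thus $\beta_c\sim2\sqrt L$.

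For $\beta_c<\beta\le p^{1/13}$, Lemmas 1(a) and 3 give

$$\mathbb ES_2\le\beta^2D(t_0)=o(1)\quad\text{on }[t_0,1].$$

So $F$ is strictly convex there, and $\mu_\beta$ has exactly two atoms.

### B. Continuous replica-symmetry breaking

Now let $\beta\ge p^{1/13}$. We first show that $\mu_\beta$ is regular. Let $t_1$ be the largest $t\le1$ with $\int_{t_0}^t\gamma\le R_0$, and take a support point $t\in[t_0,t_1]$.

If $1-t\le\beta^{-2}$, then $\gamma\le\beta\le2/\ell$. Otherwise Eq. (7) gives $D\ge c\ell^2$. Lemma 5 applies to $h=n$ and to $h=\|K\|^2$, for which $\hat h=\hat n^2$. Both cases need only Lemma 1(c), not regularity. With Lemma 4 they give $\mathbb E\|K\|^2\ge c\ell^2$. Consequently

$$\theta\ge\mathbb ES_2\ge\gamma^2\,\mathbb E\|K\|^2\ge c\gamma^2\ell^2 .$$

Between support points $\gamma$ is constant and $1/\ell$ increases, and $y\le1/\ell(t_0)$. So $\gamma\le C/\ell$ on $[t_0,t_1]$. Then $\int_{t_0}^{t_1}\gamma<R_0$, which forces $t_1=1$.

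Suppose that $r_1<r_2$ are positive support points with no mass between them. Equation (7) gives

$$\int_{r_1}^{r_2}\Lambda\,dt=0,\qquad \Lambda(r_1)\ge0,\qquad \Lambda(r_2)\ge0.$$

This contradicts the strict concavity in Lemma 6. The support is therefore $\{0\}\cup[q_1,q_2]$ with $t_0<q_1\le q_2<1$.

Assume $q_1<q_2$. Then $\Lambda\equiv0$ on $[q_1,q_2]$, and Eqs. (4) and (5) give

$$\gamma=\frac{\mathbb ES_3}{2\,\mathbb E\operatorname{tr}H^3}\ \text{ on }[q_1,q_2),\qquad \gamma'=\frac{\mathbb EQ}{2\,\mathbb E\operatorname{tr}H^3}\ \text{ on }(q_1,q_2).\tag{19}$$

Smoothness follows by the argument of [12]. The time derivative of any polynomial moment of derivatives of $\Phi$ is affine in $\gamma$, with such moments as coefficients. The first formula therefore improves the regularity of $\gamma$ indefinitely.

By Eq. (16), $\gamma\asymp\ell^{-1}$ and $\gamma'\asymp\ell^{-3}$. Moreover, $\mathbb ES_2=\theta$ gives $w\hat D\asymp\ell^2$, and so

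$$1-t=D/\theta\asymp\ell^2\quad\text{on }[q_1,q_2].$$

This proves the estimate on the density. Together with $\beta=\gamma(q_2)\le C/\ell(q_2)$, it also gives $1-q_2\asymp\beta^{-2}$.

At $q_1$ we have $\chi_0\asymp1/\ell$, and Eq. (17) gives $D\asymp\varepsilon\ell$. Hence $\ell(q_1)\asymp\varepsilon$. Thus $1-q_1\asymp\varepsilon^2$, and the jump of $\gamma$ at $q_1$ is of order $1/\varepsilon$.

At $q_2$ we argue as in [9], using $\chi=\hat\beta(1-B^2)$. Let $\langle\cdot\rangle$ be the average with weight $\rho(1-B^2)^2dY$. By Lemma 4 this weight is a nonincreasing function of $|B|$ times $\sqrt{1-B^2}\,dB$. Hence $\langle B^2\rangle\le1/4$, and Eqs. (16) and (19) give

$$\gamma(q_2-)=(1+o(1))\frac{2\beta\langle B^2\rangle}{1-\langle B^2\rangle}\le\big(\tfrac23+o(1)\big)\beta .$$

It remains to decide when $q_1<q_2$.

### C. The Gardner temperature

Put $\beta_*=3/(\sqrt2\,\varepsilon)$. We first evaluate $\varepsilon$. Write

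$$\max_bg_b=\sqrt{2L}+\frac{\zeta-\frac12\ln(4\pi L)}{\sqrt{2L}}.$$

The variable $\zeta$ converges to a Gumbel variable, and its negative part has uniformly bounded exponential moments of every order. With $\nu=2-\sqrt2$, the probability in Eq. (15) is the mean of the standard Gaussian tail at the point

$$\nu\sqrt L+\frac{\zeta-\frac12\ln(4\pi L)}{\sqrt L}.$$

Divided by its value at $\zeta=0$, this tail tends to $e^{-\nu\zeta}$ and is bounded by $1+e^{-C\zeta}$. Since $\mathbb Ee^{-\nu\zeta}\to\Gamma(1+\nu)$,

$$\varepsilon\sim\frac{\Gamma(\nu)}{4\pi\sqrt L}\,(4\pi L)^{\nu/2}\,p^{-\nu^2/2}.$$

Thus $\beta_*$ has the asymptotics claimed for $\beta_G$ in Eq. (8). In particular $\beta_*\gg p^{1/13}$.

Lemma 1(a) gives $\int\chi^2dY=\int\chi\,dB\le4\hat\beta/3$, with equality if $q_1=q_2$. By Eq. (17),

$$\mathbb ES_2\big|_{t=q_1}\le(1+O(p^{-c}))\,\beta/\beta_*,\tag{20}$$

again with equality in the 1RSB case. A nondegenerate interval has $\Lambda(q_1)=0$, so it requires $\beta\ge(1-o(1))\beta_*$. A 1RSB state has $\Lambda(q_1)\ge0$, so it requires $\beta\le(1+o(1))\beta_*$. We now show that the change occurs exactly once in $[\beta_*/2,2\beta_*]$.

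*The 1RSB branch.* For $\gamma\equiv y$ on $[0,1)$, consider

$$z=\ln\mathcal Z,\qquad d=D(1),\qquad e_2=\mathbb ES_2\big|_{t=1}$$

as functions of $y$ and $v=\ln\beta$ on the box $|y-2\sqrt L|\le1$, $|v-\ln\beta_*|\le2$. By Lemma 3, $z-L$ and $d$ are $O(p^{-c})$. When $y=2\sqrt L+O(p^{-c})$, Eq. (17) gives

$$e_2=e^v/\beta_*+O(p^{-c}),\qquad d\asymp\beta_*^{-2}.$$

The derivatives of $z$, $d$ and $e_2$ up to order three are $O(L^C)$, where for $e_2$ we take $y$ as in the last display. To see this, express them through the integrals $\mathbb E[e^{yf}h]$ at $x=W_1$, with $h=1,\ n,\ \beta^2\|K\|^2$.

- A $y$-derivative inserts $f$. This factor is $O(\sqrt L)$ apart from Gaussian tails of relative weight $p^{-100}$.
- For $v$-derivatives use $\partial_vf=-\operatorname{Ent}/\beta$ and $\partial_v\ln M_a=\ln M_a+\operatorname{Ent}$. The entropy and its derivatives are $O(L^C)$.
- Both $n$ and $\|K\|^2$ are sums of $O(p^3)$ monomials $\mathfrak m$ in the $M_a$, with positive coefficients. Each satisfies $|\partial_v^k\mathfrak m|\le L^C\mathfrak m+p^{-100}$ for $k\le3$.

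Interpolation now shows that the first and second derivatives of $z$ and $d$ are $O(p^{-c})$, and that $\partial_ve_2=e^v/\beta_*+O(p^{-c})$.

Consider a 1RSB measure at inverse temperature $\beta$, with upper atom $q$ and plateau height $y_1$. Rescale by setting $y=y_1\sqrt q$ and $e^v=\beta\sqrt q$. Then $D(q)=d$, $\Lambda(q)=\theta-e_2/q$, and

$$\mathcal P=\frac z{y_1}+\frac\theta4\big[y_1(1-(1-q)^2)+\beta(1-q)^2\big].$$

Since $\partial_{y_1}\mathcal P=-F(q)/2$, the conditions $F'(q)=F(q)=0$ become

$$q=1-d/\theta,\qquad z-y\,\partial_yz=\tfrac14y^2(\theta+d).\tag{21}$$

By the derivative estimates, the second equation has a unique solution $y(v)$ in the box, with

$$y(v)=2\sqrt L+O(p^{-c}),\qquad y'(v)=O(p^{-c}).$$

Along this branch $\beta=e^v/\sqrt q$ increases strictly and $\Lambda(q)$ decreases strictly. So $\Lambda(q)$ vanishes at exactly one value $\beta_G=(1+O(p^{-c}))\beta_*$.

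By Eq. (18), any 1RSB minimizer with $\beta\in[\beta_*/2,2\beta_*]$ lies on this branch. It has $\Lambda(q)\ge0$, so $\beta\le\beta_G$.

*Optimality up to $\beta_G$.* Conversely, take a point of the branch with $\Lambda(q)\ge0$. Its measure is admissible, and it is regular because $1-q\asymp\beta^{-2}$. By Lemma 6, $F''$ is concave on $(t_0,q)$ and on $(q,1)$.

Since $F''(q)\ge0$, on $(t_0,q)$ the function $F''$ can change sign only from negative to positive. On $(q,1)$ it can change sign only from positive to negative. We also know that

$$F'(t_0)<0=F'(q)<F'(1).$$

Hence $F'\le0$ on $[t_0,q]$ and $F'\ge0$ on $[q,1]$. So $F\ge F(q)=0$ on $[t_0,1]$, and Lemma 3 shows that the measure is optimal.

Therefore $q_1<q_2$ exactly when $\beta>\beta_G$. Since $\varepsilon\asymp1/\beta_G$, the estimates of Sec. V B complete the proof of the Theorem. ∎

## VI. Conclusions

We have determined the minimizer of the Parisi functional of the balanced Potts glass at all temperatures for sufficiently large $p$. In the units of [3], the one-level solution is exact between

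$$T_c\sim\tfrac12\sqrt{p/\ln p}\qquad\text{and}\qquad T_G\sim\frac{\Gamma(2-\sqrt2)}{3\sqrt{2\pi}}\;\frac{p^{\,2\sqrt2-5/2}}{(4\pi\ln p)^{(\sqrt2-1)/2}} .$$

Below $T_G$ a single continuous band appears, and no further gap ever opens. This proves the two-phase scenario of [1] for many states. It also confirms, for large $p$, the expectation of [3] that the lowest-temperature phase has continuous replica-symmetry breaking.

The second transition is driven by the rare sites at which two colors are almost tied. Their density $\varepsilon$ fixes both $\beta_G$ and the width of the band, and Eq. (12) reduces their behavior to that of Ising spins. The argument uses the Ising inequalities (I1)–(I3) as quoted and gives no explicit value of $p_0$. It does not cover small $p$, including the range $p<4$ studied in [3].
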